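\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\PL}{\mathsf{PL}}
\newcommand{\ST}{\mathsf{ST}}
\newcommand{\RUN}{\mathsf{RUN}}
\newcommand{\LINE}{\mathsf{LINE}}
\newcommand{\iO}{\mathsf{iO}}
\newcommand{\Enc}{\mathsf{Enc}}

\title{On the Optimality of Gradient Descent for Polyak-\L ojasiewicz Functions Beyond the Oracle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yue, Fang and Lin proved that no deterministic first-order method improves on Gradient Descent for smooth Polyak-\L ojasiewicz (PL) functions. Like every oracle bound, their theorem leaves open whether an algorithm that reads the program of the objective can do better. We give a conditional negative answer. Assume subexponentially secure indistinguishability obfuscation and injective pseudorandom generators. We prove that the best exponent of the condition number $\kappa$ in the running time of PL minimization \emph{equals} the best exponent of $T$ in the time needed to predict the outcome of $T$ iterations of an arbitrary Boolean circuit. Under the randomized Strong Exponential Time Hypothesis, no algorithm therefore runs in time $\kappa^{1-\delta}\poly(N)$ on inputs of size $N$. Under the same assumptions, the rate $\eps^{-2}$ of Gradient Descent for finding stationary points, the rates $\eps^{-(p+1)/p}$ of higher-order methods, and the cost of $\sqrt\kappa$ gradient evaluations in Nesterov's method cannot be improved by a polynomial factor. The main tool is unconditional. It turns a verifiable computation of length $T$ into a globally PL function with condition number about $T$, described by a program of size polynomial in $\log T$.
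\end{abstract}

\section{Introduction}
This paper is about the running time needed to solve
\begin{equation}
    \min_{\x\in\R^d} f(\x)
\end{equation}
when $f$ is $L$-smooth and obeys the $\mu$-Polyak-\L ojasiewicz ($\mu$-PL) inequality \citep{polyak,loj}
\begin{equation}
    \|\nabla f(\x)\|^2\ge 2\mu\,(f(\x)-f^*)\qquad\text{for all }\x\in\R^d .
\end{equation}
Write $\kappa=L/\mu$. The inequality is a common explanation for the fast convergence of gradient methods on non-convex models, such as wide neural networks \citep{liu} and the linear quadratic regulator \citep{fazel}. It implies that Gradient Descent reaches accuracy $\eps$ in $O(\kappa\log\frac1\eps)$ steps. For strongly convex functions, momentum replaces $\kappa$ by $\sqrt\kappa$ \citep{nesterov04}. Yue, Fang and Lin \citep{yfl} showed that PL functions admit no such improvement by a deterministic algorithm that sees $f$ only through its gradients.

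In applications, however, $f$ is given by a program, and an algorithm is free to inspect it. This freedom can matter. Nesterov's smoothing technique \citep{nesterov05} uses the structure of the objective to gain a square root over the oracle lower bound for non-smooth convex problems. The standard hard instances are even more fragile: their minimizers can be read off from their formulas. So the following question remains.

\textit{``Can any algorithm, given the full program of a smooth PL function, be polynomially faster in $\kappa$ than Gradient Descent?''}

A negative answer has to be conditional. If $\mathrm{P}=\mathrm{NP}$, one can find a point with a small gradient in time polynomial in the input size $N$, with only logarithmic dependence on $\kappa$. We work under a standard cryptographic assumption, stated as Assumption~\ref{ass:crypto}, and prove the following.

\begin{itemize}
\item \textbf{Accelerating PL minimization is equivalent to accelerating all iterative computation.} Up to an arbitrarily small change in $\alpha$, PL functions can be minimized in time $\kappa^\alpha\poly(N)$ if and only if the outcome of $T$ iterations of any circuit can be found in time $T^\alpha\poly(N)$. The randomized Strong Exponential Time Hypothesis (SETH) then excludes every $\alpha<1$. For algorithms with polynomial memory, the weaker Exponential Time Hypothesis (ETH) suffices (Theorem~\ref{thm:main}).
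\item \textbf{The classical rates for stationary points are optimal.} The same equivalence holds for the rate $\eps^{-2}$ of Gradient Descent. The lower bound extends to the rate $\eps^{-(p+1)/p}$ of $p$th-order methods \citep{np06,birgin} (Theorem~\ref{thm:main}).
\item \textbf{Nesterov's method is optimal.} Under SETH, minimizing a smooth strongly convex function takes as long as $\kappa^{1/2-o(1)}$ gradient evaluations, even when polynomial work in $d$ and $\kappa$ is free (Theorem~\ref{thm:convex}).
\end{itemize}

It is not enough to obfuscate the instance of \citep{yfl}. Its dimension is at least of order $\kappa$, so polynomial time already suffices to solve it. Moreover, obfuscation cannot in general make a program behave like an oracle \citep{barak}. Our instance is instead recursive. It stores a constant number of checkpoints of a long computation and passes from each to the next by minimizing a smaller instance in a shared workspace. A level of recursion multiplies the length of the computation by a large constant $B$, and the condition number by only $O(B)$. The main difficulty is to reuse the workspace without creating any stationary point, since a single saddle would violate the PL inequality. A hybrid argument then shows that a fast minimizer for these functions could predict any computation.

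\subsection*{Notation}
Vectors are bold and $\|\cdot\|$ is the Euclidean norm or the induced norm on tensors. The $\nu$th derivative of $f$ is $\nabla^\nu f$, and $f^*=\inf f$. A function is $L$-smooth if its gradient is $L$-Lipschitz. Every such function satisfies
\begin{equation}
    \|\nabla f(\x)\|^2\le 2L\,(f(\x)-f^*).
    \label{equ:selfbound}
\end{equation}
A point is $\eps$-optimal if $f(\x)-f^*\le\eps$. The \emph{sign pattern} of $\x\in\R^w$ is the string in $\{0,1\}^w$ whose ones mark the positive coordinates. We write $u_+=\max\{u,0\}$, and $|C|$ for the size of a circuit $C$.

\section{Related Work}

\textbf{Oracle Lower Bounds} The oracle model is due to Nemirovski and Yudin \citep{ny83}. Tight bounds are known for smooth convex functions \citep{nesterov04}, for stationary points \citep{carmon}, and for PL functions \citep{yfl}. Recent work treats other PL exponents and stochastic oracles \citep{masiha}, heavy-tailed noise \citep{ou}, minimax problems \citep{pan}, and nondegenerate systems of equations \citep{yudin}. All of these results restrict how the algorithm accesses the objective.

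\noindent\textbf{Explicitly Given Objectives} Finding an approximate KKT point of an explicitly given function is $\mathrm{PPAD}\cap\mathrm{PLS}$-complete \citep{fghs}. Hollender and Zampetakis \citep{hz} proved that finding an unconstrained stationary point is $\mathrm{PLS}$-complete. Hub\'a\v{c}ek and Yogev \citep{hy} derived the hardness of continuous local search from obfuscation. These are the closest results to ours. They give evidence against running times polynomial in $\log\frac1\eps$, but they do not impose the PL inequality or identify the exponent of $1/\eps$. For example, the instances of \citep{hz} lie in the plane, where the same paper gives an algorithm with $O(1/\eps)$ queries. Fine-grained lower bounds are known for some specific problems, including kernel methods \citep{backurs} and linear systems \citep{bafna}. We know of no earlier result that recovers the rate of Gradient Descent or of Nesterov's method as a lower bound on running time.

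\noindent\textbf{Cryptographic Tools} Verifiable lines originate with Abbot, Kane and Valiant \citep{akv}. Bitansky, Paneth and Rosen \citep{bpr} showed that obfuscation makes them hard. Our Lemma~\ref{lem:crypto} is a version of this fact that preserves the exponent. Its proof combines punctured programs \citep{sw} with the step-by-step hybrids of succinct garbling \citep{bglpt,chjv}. The idea of transferring worst-case sequential hardness in this way comes from time-lock puzzles \citep{timelock}; see also \citep{bg} for local search.

\section{Preliminaries}

\subsection{Upper bound on PL functions}
We need the classical analysis of Gradient Descent \citep{polyak,karimi} in a form that allows rounding errors. Appendix~\ref{app:gd} contains the proof.

\begin{theorem}
\label{thm:gd}
Let $f$ be $L$-smooth, and let $\x^{(k+1)}=\x^{(k)}-\frac1L\nabla f(\x^{(k)})+\be^{(k)}$ with $\|\be^{(k)}\|\le\xi$. Then
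\begin{equation}
    f(\x^{(k+1)})\le f(\x^{(k)})-\frac{\|\nabla f(\x^{(k)})\|^2}{2L}+\frac{L\xi^2}{2}.
    \label{equ:descent}
\end{equation}
If $f$ is also $\mu$-PL with $\mu\le L$, then $f(\x^{(k)})-f^*\le(1-1/\kappa)^k\,(f(\x^{(0)})-f^*)+\kappa L\xi^2/2$.
\end{theorem}

\subsection{Definitions of problems and algorithms}
Algorithms are randomized random-access machines, with time and memory counted in bits. A \emph{description of size $s$} of $f:\R^d\to\R$, where $s\ge d$, is a deterministic program of length at most $s$ with the following property. Given an integer $b\ge1$ and a point $\x$ with coordinates in $2^{-b}\mathbb Z\cap[-2^b,2^b]$, it returns $f(\x)$ and $\nabla f(\x)$ with error at most $2^{-b}$, within $sb^3$ steps. This is essentially the white-box model of \citep{hz}.

Each problem below has a \emph{scale}, which is the number of iterations of its standard method up to logarithms. Numerical parameters are rationals written in binary. The \emph{input size} $N$ is the size of the description or circuit plus the bit length of the remaining data.

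\begin{itemize}
\item $\PL$. The input is $L\ge\mu>0$, $\Delta$, $\eps$, and a description of an $L$-smooth $\mu$-PL function with $f(\zero)-f^*\le\Delta$. Find an $\eps$-optimal point. The scale is $\kappa$.
\item $\ST_p$, for a fixed integer $p\ge1$. The input is $L_p$, $\Delta$, $\eps$, and a description of a function with $L_p$-Lipschitz $p$th derivative and $f(\zero)-f^*\le\Delta$. Find $\x$ with $\|\nabla f(\x)\|\le\eps$. The scale is $1+\Delta L_p^{1/p}\eps^{-(p+1)/p}$.
\item $\RUN$. The input is a circuit $\Phi:\{0,1\}^m\to\{0,1\}^m$ and an integer $T$. Decide whether the first bit of the $T$th iterate $\Phi^T(0^m)$ is $1$. The scale is $T$.
\end{itemize}

An algorithm has \emph{exponent} $\alpha\ge0$ if it stops within $(\text{scale})^\alpha N^{O(1)}$ steps and is correct with probability at least $2/3$ on every valid input. It has \emph{polynomial memory} if it uses $N^{O(1)}$ bits. Nothing is required of its answer on invalid inputs, but we enforce its resource bounds on them by stopping it. For a problem $\mathsf P$, let $\alpha(\mathsf P)$ be the infimum of the exponents of its algorithms. Direct simulation gives $\alpha(\RUN)\le1$.

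\subsection{Verifiable lines}
A \emph{line} of length $T$ and width $w$ consists of labels $\ell_0,\dots,\ell_T\in\{0,1\}^w$ and a circuit $S$ such that, for $0\le t\le T$,
\begin{equation}
    S(t,z)=\begin{cases}\ell_{\min\{t+1,T\}},& z=\ell_t,\\ \bot,& z\ne\ell_t.\end{cases}
\end{equation}
So $S$ recognizes each label and advances it by one step. For $t>T$ we put $\ell_t=\ell_T$ and $S(t,\cdot)=S(T,\cdot)$. The problem $\LINE$ asks for $\ell_T$, given $(S,\ell_0,T)$. Its scale is $T$. Lines play the role that zero-chains play in the oracle model.

\subsection{Hardness assumptions}
Fix $\gamma>0$. Two distributions indexed by a security parameter $\lambda$ are \emph{indistinguishable} if, for all large $\lambda$, every circuit of size at most $2^{\lambda^\gamma}$ accepts them with probabilities that differ by at most $2^{-\lambda^\gamma}$.

\begin{assumption}
\label{ass:crypto}
For some $\gamma\in(0,1)$ the following exist.
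\begin{enumerate}
\item A randomized polynomial-time algorithm $\iO$ that maps $(1^\lambda,C)$ to a circuit computing the same function as $C$. Its outputs on any two circuits that have the same size $\poly(\lambda)$ and compute the same function are indistinguishable.
\item A polynomial-time injective map $\mathsf G:\{0,1\}^\lambda\to\{0,1\}^{2\lambda}$ whose output on a uniform input is indistinguishable from uniform.
\end{enumerate}
\end{assumption}

The first object is an indistinguishability obfuscator. Jain, Lin and Sahai \citep{jls} construct one from subexponential forms of well-studied assumptions. The second exists if subexponentially secure one-way permutations do.

We use one standard consequence, which holds after decreasing $\gamma$ \citep{ggm,bw,sw}. There is a \emph{puncturable pseudorandom function} $\mathsf K:\{0,1\}^\lambda\to\{0,1\}^\lambda$. It is computed in polynomial time from a random $\lambda$-bit key, and oracle access to it is indistinguishable from oracle access to a random function. In addition, for each set $P$ of $\poly(\lambda)$ inputs there is an efficiently computed punctured key that evaluates $\mathsf K$ outside $P$. Given this key, the values of $\mathsf K$ on $P$ are indistinguishable from independent uniform strings.

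We use the randomized forms of SETH and ETH \citep{ip}. SETH implies that, for every $\delta>0$, satisfiability of CNF formulas in $n$ variables cannot be decided in time $2^{(1-\delta)n}N^{O(1)}$. ETH says that, for some $\delta>0$, 3-SAT cannot be decided in time $2^{\delta n}N^{O(1)}$.

\section{Main results}
\label{sec:main}
We first turn a line into a PL function, using no hardness assumption. Fix an integer $p\ge1$ and an integer $B\ge3$ such that $12B$ is a square. Fix a line of width $w$, padding the labels so that $w$ is a square. Put
\begin{equation}
    n=2B,\qquad R=6n,\qquad M=3nw .
\end{equation}

The construction uses a few simple components. Let $\chi:\R\to[0,1]$ be a nonincreasing $C^{p+1}$ function that equals $1$ on $(-\infty,0]$, equals $0$ on $[1,\infty)$, and is a polynomial with rational coefficients on $[0,1]$. For a unit vector $\bv\in\R^w$, define
\begin{equation}
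    \omega(u)=\chi(8u-1),\qquad
    \sigma(u)=\int_0^u\chi(|\tau|-2)\,d\tau,\qquad
    \varphi_{\bv}(\x)=\tfrac12\|\x\|^2-\sigma(\langle\bv,\x\rangle)+\tfrac12 .
\end{equation}
Thus $\omega(u)=1$ for $u\le\frac18$ and $\omega(u)=0$ for $u\ge\frac14$. Also $|\sigma|\le3$, and $\sigma(u)=u$ for $|u|\le2$. The function $\varphi_{\bv}$ is a bowl centered at $\bv$ that differs from $\frac12\|\x\|^2$ by a bounded amount.

We define functions $F_{j,t}:\R^{jnw}\to\R$, for integers $j,t\ge0$, by induction on $j$. Minimizing $F_{j,t}$ will amount to moving from $\ell_t$ to $\ell_{t+B^j}$. Let $F_{0,t}=0$ on the one-point space $\R^0$.

For $j\ge1$, split the variable as $\z=(\x_1,\dots,\x_n,\y)$, with \emph{registers} $\x_i\in\R^w$ and a \emph{workspace} $\y\in\R^{(j-1)nw}$. For $1\le i\le n$, let $\bv_i\in\{\pm w^{-1/2}\}^w$ have sign pattern $\ell_{t+iB^{j-1}}$, and abbreviate
\[
    F_i=F_{j-1,\;t+(i-1)B^{j-1}} .
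\]
Define
\begin{equation}
    U_i=\sum_{l\le i}\varphi_{\bv_l}(\x_l)+\sum_{l>i}\left(\tfrac12\|\x_l\|^2+4\right),
    \qquad
    D_i=U_{i-1}-U_i=\tfrac72+\sigma(\langle\bv_i,\x_i\rangle)>0 .
\end{equation}
Each register $i$ has three \emph{stages}:
\begin{equation}
\label{equ:stages}
\begin{aligned}
    H_{3i-3}&=U_{i-1}-\omega(F_i(\y))\,D_i+F_i(\y)+2(n-i)+1 &&\text{(search)},\\
    H_{3i-2}&=U_i+F_i(\y)+2(n-i)+1 &&\text{(hold)},\\
    H_{3i-1}&=U_i+\tfrac12\|\y\|^2+2(n-i) &&\text{(release)}.
\end{aligned}
\end{equation}
In the search stage, register $i$ is attracted to $\bv_i$ only after the workspace has nearly minimized $F_i$. In the hold stage it is attracted regardless of the workspace. The release stage frees the workspace for its next use.

The accuracy of the registers selects the stage. For $1\le r\le3n-1$, let
\begin{equation}
    A_r=M E_{\lceil r/3\rceil}+r-3n,\qquad\text{where}\quad E_i=\sum_{l\le i}\|\x_l-\bv_l\|^2 .
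\end{equation}
The hard instance is
\begin{equation}
\label{equ:instance}
    g=H_0+\sum_{r=1}^{3n-1}\chi(A_r)\,(H_r-H_{r-1}),
    \qquad
    F_{j,t}(\z)=\frac1R\,g\bigl(\sqrt R\,\z\bigr).
\end{equation}
Since $A_{r+1}\ge A_r+1$, at most two consecutive stages are mixed at any point. The next lemma collects what we need; its proof is in Appendix~\ref{app:instance}.

\begin{lemma}
\label{lem:instance}
There is an integer $C_0\ge1$, depending only on $p$ and $\chi$, for which the following hold. Put $\Lambda_j=C_0^jM$ and $\mu_j=M^{-1}(8R)^{-j}$, and let $F=F_{j,t}$.
\begin{enumerate}
\item\label{p:range} $\min F=0$, and $\left|F(\z)-\frac12\|\z\|^2\right|\le1$ for all $\z$.
\item\label{p:read} If $j\ge1$ and $F(\z)\le\frac12$, then register $B$ of $\z$ has sign pattern $\ell_{t+B^j}$.
\item\label{p:grad} $\|\nabla F(\z)\|^2\ge\mu_j\min\{F(\z),1\}$ for all $\z$.
\item\label{p:smooth} $F$ is $C^{p+1}$, and $\|\nabla^\nu F\|\le\Lambda_j^\nu R^{j(\nu-2)/2}$ for $2\le\nu\le p+1$.
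\item\label{p:eval} From $(S,T,t,\ell_t)$ and $j$ in unary, one can compute in polynomial time a description of $F$ of polynomial size.
\end{enumerate}
\end{lemma}

Because $C_0$ does not depend on $B$, the loss per level becomes negligible for large $B$.

\begin{theorem}
\label{thm:embed}
Fix $p\ge1$ and $\eta>0$. A line of length $T\ge2$ and width $w$ can be transformed in polynomial time into valid instances of $\PL$ and of $\ST_p$ with dimension $O(w\log T)$ and scale $O(w^5T^{1+\eta})$. In both instances, $\ell_T$ is the sign pattern of a fixed block of coordinates of every solution. Consequently,
\[
    \alpha(\LINE)\le\alpha(\PL)\qquad\text{and}\qquad\alpha(\LINE)\le\alpha(\ST_p).
\]
\end{theorem}

\begin{proof}
Choose $B$ with $B^\eta\ge96C_0^4$. Let $k=\lceil\log_BT\rceil$ and $f=F_{k,0}$. By Lemma~\ref{lem:instance}, $f^*=0$, $f(\zero)\le\Delta:=1$, and $f$ is $L$-smooth for $L=\Lambda_k^2$. Any point with $f(\z)\le\frac12$ displays $\ell_{B^k}=\ell_T$.

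We check the PL inequality. The function $h=f-\frac12\|\z\|^2$ takes values in $[-1,1]$ and is $2L$-smooth. So $\|\nabla h\|^2\le8L$ by \eqref{equ:selfbound}. Since $\z=\nabla f-\nabla h$,
\[
    f\le1+\tfrac12\|\z\|^2\le1+\|\nabla f\|^2+\|\nabla h\|^2\le9L+\|\nabla f\|^2 .
\]
Where $f\ge1$, property~\ref{p:grad} gives $\|\nabla f\|^2\ge\mu_k$, and hence $f\le(10L/\mu_k)\|\nabla f\|^2$. Where $f<1$, the same bound follows directly from property~\ref{p:grad}. Therefore $f$ is $\mu$-PL with $\mu=\mu_k/(20L)$, and
\[
    \kappa=\frac{20L^2}{\mu_k}=20M^5\,(96C_0^4B)^k\le20M^5(BT)^{1+\eta}.
\]
Taking $\eps=\frac12$ gives the instance of $\PL$.

For $\ST_p$, take $L_p=\Lambda_k^{p+1}R^{k(p-1)/2}$ and a power of two $\eps$ with $\mu_k/8\le\eps^2\le\mu_k/2$. By property~\ref{p:grad}, $\|\nabla f(\z)\|\le\eps$ implies $f(\z)\le\frac12$. The scale is at most
\[
    1+\Lambda_k^{\frac{p+1}{p}}R^{\frac{k(p-1)}{2p}}\bigl(8M(8R)^k\bigr)^{\frac{p+1}{2p}}
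    \le1+8M^3(8C_0^2R)^k\le9M^3(BT)^{1+\eta}.
\]
An algorithm with exponent $\alpha$ for either problem thus gives an algorithm with exponent $(1+\eta)\alpha$ for $\LINE$. Since $\eta$ is arbitrary, the last claim follows.
\end{proof}

The states of an ordinary computation cannot be verified, so they do not form a line. They can, however, be encoded so that an efficient algorithm cannot tell the difference. This gives the next lemma, proved in Appendix~\ref{app:crypto}.

\begin{lemma}
\label{lem:crypto}
Under Assumption~\ref{ass:crypto}, an algorithm with exponent $\alpha$ for $\LINE$ yields an algorithm with exponent $\alpha$ for $\RUN$. If the former has polynomial memory, so does the latter.
\end{lemma}

We can now prove the main theorem.

\begin{theorem}
\label{thm:main}
Under Assumption~\ref{ass:crypto}, the following hold for every $p\ge1$.
\begin{enumerate}
\item $\alpha(\PL)=\alpha(\ST_1)=\alpha(\RUN)\le\alpha(\ST_p)$.
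\item If SETH holds, then $\alpha(\RUN)=1$. Hence no algorithm for $\PL$ or $\ST_p$ has exponent less than $1$.
\item If ETH holds, then no algorithm for $\PL$ or $\ST_p$ with polynomial memory has exponent less than $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Part 1.} Theorem~\ref{thm:embed} and Lemma~\ref{lem:crypto} show that $\alpha(\RUN)$ is at most $\alpha(\PL)$ and $\alpha(\ST_p)$. For the reverse inequalities, run Gradient Descent from $\zero$ with rounding and apply Theorem~\ref{thm:gd}.

For $\PL$ we may assume $\eps<\Delta$. With $L\xi^2\le\eps/\kappa$, the iterate is $\eps$-optimal after $O(\kappa\log(2\Delta/\eps))$ steps.

For $\ST_1$, take $\xi=\eps/(4L_1)$ and compute gradients with error at most $\eps/8$. Leave the iterate unchanged if the computed gradient has norm at most $3\eps/4$; it is then a solution. Otherwise the true norm exceeds $\eps/2$, and by \eqref{equ:descent} the step decreases $f$ by at least $\eps^2/(16L_1)$. So the iterate is a solution after $\lceil16L_1\Delta/\eps^2\rceil+1$ steps.

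In both cases the gap stays below $2\Delta$. By \eqref{equ:selfbound}, all iterates have norm $2^{O(N)}$, and $O(N)$ bits per coordinate suffice. One step is therefore a circuit of size $\poly(N)$. Each bit of the final iterate is the answer to an instance of $\RUN$. Solving these instances, with majority voting to reduce the error, proves $\alpha(\PL),\alpha(\ST_1)\le\alpha(\RUN)$.

\textit{Part 2.} Given a formula in $m$ variables, let $\Phi$ act on a flag bit and an $m$-bit counter. It sets the flag if the counter satisfies the formula, and then increments the counter. After $T=2^m$ iterations, the flag records satisfiability. An exponent below $1$ for $\RUN$ would thus contradict SETH.

\textit{Part 3.} Suppose such an algorithm exists. Theorem~\ref{thm:embed} with small $\eta$, followed by Lemma~\ref{lem:crypto}, gives an algorithm $\mathsf A$ for $\RUN$ with polynomial memory and exponent $\beta<1$. We apply $\mathsf A$ to its own computation.

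Fix an integer $k$, and reduce the error of $\mathsf A$ to $1/(10k)$ by repetition. Given $(\Phi,T)$, replace the $t$th coin of $\mathsf A$ by the first bit of $\mathsf K(t)$, for a random key and $\lambda=\lceil N^{2/\gamma}\rceil$. As $\mathsf A$ runs in time $2^{O(N)}$, its error stays below $1/(5k)$ for large $N$. Once the input and the key are fixed, one step of $\mathsf A$ is a circuit $\Phi'$ of size $\poly(N)$. Encode configurations so that the initial one is zero, halting ones are fixed, and the first bit records acceptance.

We have transformed $(\Phi,T)$, in polynomial time, into an instance $(\Phi',T')$ with $T'\le T^\beta\poly(N)$. The two have the same answer except with probability $1/(5k)$. Apply the transformation $k$ times and then simulate directly. This solves $\RUN$ in time $T^{\beta^k}\poly(N)$ with error at most $1/5$. By the reduction in Part 2, 3-SAT in $m$ variables is solved in time $2^{\beta^km}\poly(N)$ for every fixed $k$, contradicting ETH.
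\end{proof}

Strongly convex functions need a different formulation, because the ellipsoid method minimizes them in time $\poly(N)$. The meaningful question is how many gradient evaluations the running time is worth. Nesterov's method corresponds to $\delta=0$ in the next statement, which is proved in Appendix~\ref{app:convex}.

\begin{theorem}
\label{thm:convex}
Suppose that Assumption~\ref{ass:crypto} holds and $\alpha(\RUN)=1$, as is the case under SETH. Restrict $\PL$ to functions on $\R^d$ that are $\mu$-strongly convex. Let $s$ be the size of the description, and let $\Pi$ be $\log s$ plus the bit length of $(L,\mu,\Delta,\eps)$. For all constants $\delta,c>0$, no algorithm solves this problem in time
\begin{equation}
\label{equ:convextime}
    O\Bigl(\bigl(\kappa^{1/2-\delta}\,s+(d\kappa)^c\bigr)\,\Pi^c\Bigr).
\end{equation}
\end{theorem}

\section{Conclusion}
Under Assumption~\ref{ass:crypto}, minimizing a PL function with condition number $\kappa$ is as hard, in the exponent, as iterating an arbitrary circuit $\kappa$ times. With SETH, the gap between $\kappa$ for PL functions and $\sqrt\kappa$ for strongly convex functions, found in \citep{yfl} for gradient oracles, persists for algorithms that read the objective.

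The lower bounds are conditional, although Theorem~\ref{thm:embed} is not. The hypothesis $\alpha(\RUN)=1$ is necessary for $\alpha(\PL)=1$. We do not know whether obfuscation can be replaced by a weaker assumption. Our results determine exponents only, so they do not capture the factor $\log\frac1\eps$. They also leave open whether special families, such as PL polynomials of low degree, admit faster algorithms.

\appendix

\section{Proof of Theorem \ref{thm:gd}}
\label{app:gd}
For every $\mathbf h$, smoothness gives
\[
    f(\x+\mathbf h)\le f(\x)+\langle\nabla f(\x),\mathbf h\rangle+\frac L2\|\mathbf h\|^2
    =f(\x)-\frac{\|\nabla f(\x)\|^2}{2L}+\frac L2\Bigl\|\mathbf h+\frac{\nabla f(\x)}L\Bigr\|^2 .
\]
This proves \eqref{equ:descent}. Under the PL inequality, each step multiplies the gap by at most $1-1/\kappa$ and then adds at most $L\xi^2/2$. Summing the geometric series proves the second claim. \qed

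\section{Omitted proofs in Section \ref{sec:main}}

\subsection{Proof of Lemma \ref{lem:instance}}
\label{app:instance}
All five properties are trivial for $j=0$. Let $j\ge1$, and assume them for $F_1,\dots,F_n$. We work with $g$ and rescale at the end of each part. Four observations are used throughout.

\smallskip\noindent\textbf{(a) The bowls.} Let $u=\langle\bv,\x\rangle$. The vectors $\nabla\varphi_{\bv}(\x)=\x-\sigma'(u)\bv$ and $\x-\bv$ have the same component orthogonal to $\bv$. Along $\bv$, their components are $u-\sigma'(u)$ and $u-1$. These agree for $|u|\le2$. For $u>2$ we have $u-\sigma'(u)\ge u-1$. For $u<-2$ we have $|u-\sigma'(u)|\ge|u|\ge\frac12|u-1|$. Hence
\begin{equation}
\label{equ:bowl}
    \|\nabla\varphi_{\bv}(\x)\|\ge\tfrac12\|\x-\bv\| .
\end{equation}
Since $\varphi_{\bv}$ is coercive, it follows that $\varphi_{\bv}\ge\varphi_{\bv}(\bv)=0$. If $\|\x-\bv\|<1$, then $\varphi_{\bv}(\x)=\frac12\|\x-\bv\|^2$.

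\smallskip\noindent\textbf{(b) The stages decrease.} From \eqref{equ:stages},
\begin{equation}
\label{equ:diffs}
\begin{aligned}
    H_{3i-3}-H_{3i-2}&=\bigl(1-\omega(F_i)\bigr)D_i,\\
    H_{3i-2}-H_{3i-1}&=1+\bigl(F_i-\tfrac12\|\y\|^2\bigr),\\
    H_{3i-1}-H_{3i}&=\omega(F_{i+1})D_{i+1}+1-\bigl(F_{i+1}-\tfrac12\|\y\|^2\bigr)\qquad(i<n).
\end{aligned}
\end{equation}
By property~\ref{p:range} at level $j-1$, all three are nonnegative. So $H_0\ge H_1\ge\dots\ge H_{3n-1}\ge0$.

\smallskip\noindent\textbf{(c) One transition is active.} Fix a point. Its \emph{active index} is the smallest $r$ with $A_r>0$. Earlier indices have $A_{r'}\le0$ and later ones have $A_{r'}>1$. The derivatives of $\chi$ vanish outside $(0,1)$. Therefore, at this point, $g$ has the same value and derivatives up to order $p+1$ as
\begin{equation}
\label{equ:local}
    H_{r-1}+\chi(A_r)(H_r-H_{r-1}).
\end{equation}
Since $A_r>0$ and $r\le3n-1$, we also have
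\begin{equation}
\label{equ:Elower}
    E_{\lceil r/3\rceil}>1/M .
\end{equation}
If there is no active index, then $E_n\le1/M$, and $g$ agrees in the same sense with $H_{3n-1}=\frac12(E_n+\|\y\|^2)$.

\smallskip\noindent\textbf{(d) A wrong register blocks later stages.} Suppose that the sign patterns of $\x_i$ and $\bv_i$ differ. Then $E_i\ge1/w$, so $A_r\ge r\ge1$ for all $r\ge3i-2$.

\medskip\noindent\textbf{Property \ref{p:range}.} By (b), $H_{3n-1}\le g\le H_0$. In particular $g\ge0$, and equality holds at $(\bv_1,\dots,\bv_n,\zero)$. Moreover,
\[
    H_0-\tfrac12\|\z\|^2\le4n+1+2(n-1)+1=R,\qquad H_{3n-1}-\tfrac12\|\z\|^2\ge-\tfrac52n\ge-R .
\]
The rescaling in \eqref{equ:instance} preserves $\frac12\|\z\|^2$ and divides these bounds by $R$.

\medskip\noindent\textbf{Property \ref{p:read}.} If register $B$ has the wrong sign pattern, then (d) and (b) give
\[
    g\ge H_{3B-3}\ge H_{3B-2}\ge4(n-B)+2(n-B)+1>R/2 .
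\]
Rescaling does not change sign patterns, so the claim follows.

\medskip\noindent\textbf{Property \ref{p:grad}.} We show that
\begin{equation}
\label{equ:ggrad}
    \|\nabla g\|^2\ge\frac{\mu_{j-1}}8\min\{g,1\}.
\end{equation}
If there is no active index, then $\|\nabla g\|^2=2g$ by (c). Otherwise let $r$ be the active index and $i=\lceil r/3\rceil$. There are three cases.

\begin{enumerate}
\item \emph{$r=3i-2$ and $F_i(\y)\ge\frac18$.} Up to a constant, \eqref{equ:local} equals
\begin{equation}
\label{equ:search}
    U_i+\bigl(1-\chi(A_r)\bigr)\bigl(1-\omega(F_i)\bigr)D_i+F_i .
\end{equation}
Hence $\nabla_{\y}g=\bigl[1-(1-\chi(A_r))\,\omega'(F_i)\,D_i\bigr]\nabla F_i$. The bracket is at least $1$, because $\omega'\le0$ and $D_i>0$. By induction, $\|\nabla g\|^2\ge\mu_{j-1}/8$.

\item \emph{$r=3i-2$ and $F_i(\y)<\frac18$.} The middle term of \eqref{equ:search} vanishes near the point. So $\nabla_{\x_l}g=\nabla\varphi_{\bv_l}(\x_l)$ for $l\le i$. By \eqref{equ:bowl} and \eqref{equ:Elower}, $\|\nabla g\|^2\ge E_i/4>1/(4M)$.

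\item \emph{$r\in\{3i-1,3i\}$.} Here $\lceil(r-1)/3\rceil=i$ and $A_{r-1}\le0$, so $E_i<3n/M\le1$. Both $H_{r-1}$ and $H_r$ depend on $\x_1,\dots,\x_i$ only through $U_i$. By (a), for $l\le i$,
\[
    \nabla_{\x_l}g=\bigl[1+2M\chi'(A_r)(H_r-H_{r-1})\bigr](\x_l-\bv_l).
\]
The bracket is at least $1$, because $\chi'\le0$ and $H_r\le H_{r-1}$. So $\|\nabla g\|^2\ge E_i>1/M$.
\end{enumerate}

As $\mu_{j-1}\le1/M$, this proves \eqref{equ:ggrad}. Rescaling divides the squared gradient by $R$, and $\min\{g,1\}\ge\min\{g/R,1\}$. The property follows with $\mu_j=\mu_{j-1}/(8R)$.

\medskip\noindent\textbf{Property \ref{p:smooth}.} Write $\Lambda=\Lambda_{j-1}\ge M$ and $\rho=R^{(j-1)/2}\ge1$. Below, $C$ denotes constants that depend only on $p$ and $\chi$, and not on $C_0$, $B$, $w$ or $j$. Call a function $h$ \emph{controlled} if
\[
    \|\nabla^\nu h\|\le C\Lambda^\nu\rho^{(\nu-2)_+}\qquad\text{everywhere, for }0\le\nu\le p+1 .
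\]
Since $(\nu-2)_++(\nu'-2)_+\le(\nu+\nu'-2)_+$, a product of a bounded number of controlled functions is controlled. The following functions are controlled.

\begin{itemize}
\item $D_i$, because $\sigma$ and its derivatives are bounded.
\item $F_i-\frac12\|\y\|^2$. For $\nu=0$ and $\nu\ge2$ this is the induction hypothesis. The case $\nu=1$ follows from $\nu=0,2$ and \eqref{equ:selfbound}.
\item $\omega(F_i)$. Its derivatives vanish unless $F_i\le\frac14$, and there $\|\nabla F_i\|\le\Lambda$ by \eqref{equ:selfbound}. By the chain rule, its $\nu$th derivative is a sum of at most $C$ terms. Each term is a bounded factor times a product of derivatives of $F_i$ whose orders add up to $\nu$.
\item $\chi(A_r)$. Its derivatives vanish unless $E_{\lceil r/3\rceil}\le1$. There the first two derivatives of the quadratic $A_r$ have norm at most $2M\le2\Lambda$.
\end{itemize}

By \eqref{equ:diffs}, $\chi(A_r)(H_r-H_{r-1})$ is controlled. Each stage is the sum of some $U_i$, the function $\frac12\|\y\|^2$, a constant, and a controlled function. For $\nu\ge2$ we have $\|\nabla^\nu U_i\|\le Cn\le C\Lambda$. Observation (c) now gives $\|\nabla^\nu g\|\le C\Lambda^\nu\rho^{\nu-2}$ for $2\le\nu\le p+1$. Rescaling multiplies the $\nu$th derivative by $R^{(\nu-2)/2}$. The property follows for any integer $C_0\ge C$.

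\medskip\noindent\textbf{Property \ref{p:eval}.} We give a recursive procedure that knows $\ell_t$ and evaluates $g$ and $\nabla g$.

Use $S$ to test whether the sign pattern of $\x_i$ is $\ell_{t+iB^{j-1}}$. Let $i_0\in\{0,\dots,n\}$ be the number of initial registers that pass. We now know $\bv_1,\dots,\bv_{i_0}$, and can compute $A_r$ exactly for $r\le3i_0$. By (d), $A_r\ge1$ for larger $r$. So we can find the active index, and we need at most two consecutive stages, of index at most $3i_0$.

Any two consecutive stages in \eqref{equ:stages} involve only one of the functions $F_i$. Here $i\le i_0+1$, so the starting label of $F_i$ is known. One recursive call returns $F_i(\y)$ and $\nabla F_i(\y)$.

The only remaining unknown is $\bv_{i_0+1}$, which appears in $H_{3i_0}$ through the term $\omega(F_{i_0+1})D_{i_0+1}$. If the computed value of $F_{i_0+1}(\y)$ exceeds $\frac38$, the true value exceeds $\frac14$, and the term vanishes together with its gradient. Otherwise the true value is at most $\frac12$. For $j\ge2$, property~\ref{p:read} then lets us read $\bv_{i_0+1}$ from $\y$. For $j=1$, it is obtained by one call to $S$.

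In total the procedure makes $O(jn)$ calls to $S$ and polynomially many arithmetic operations. Each level applies continuous piecewise polynomial maps of fixed degree to the output of the level below. On a $b$-bit input, all quantities have magnitude $2^{O(b+j+\log w)}$, so one level amplifies numerical errors by at most a factor of this form. It therefore suffices to work with $O(j(b+j+\log w))$ bits. With schoolbook arithmetic, the running time is $b^2$ times a polynomial in the size of the data. \qed

\subsection{Proof of Lemma \ref{lem:crypto}}
\label{app:crypto}
Let $\mathsf A$ be the algorithm for $\LINE$. Let $(\Phi,T)$ be an instance of $\RUN$ of size $N$, with states $u_t=\Phi^t(0^m)$. We may assume that $N$ is large. Put $\lambda=\lceil N^{2/\gamma}\rceil$. All distinguishers below have size $2^{O(N)}$, so each use of a security property changes an acceptance probability by at most $2^{-N^2}$. All circuits are padded to a common size $\poly(\lambda)$ before obfuscation.

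\medskip\noindent\textbf{Two standard moves.} Consider a circuit that uses the key only to evaluate $\mathsf K$. Its obfuscation is published, together with some values of $\mathsf K$. Each of the following changes costs $O(2^{-N^2})$.

\begin{itemize}
\item \emph{Resampling.} Replace the values of $\mathsf K$ on a fixed set $P$ of polynomial size by independent uniform strings. To justify this, first replace the key by the punctured key and a table of the values on $P$. The function is unchanged, so the security of $\iO$ applies. Then replace the table by a uniform one, using the security of the punctured key.
\item \emph{Deletion.} Suppose that a uniform string $a\in\{0,1\}^\lambda$ is independent of everything else and is used only in tests ``$z=a$''. Replace these tests by ``false''. To justify this, first store $\mathsf G(a)$ and test $\mathsf G(z)=\mathsf G(a)$. The function is unchanged because $\mathsf G$ is injective. Next replace $\mathsf G(a)$ by a uniform string. Except with probability $2^{-\lambda}$, this string is outside the range of $\mathsf G$. The tests then always fail, and the security of $\iO$ lets us remove them.
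\end{itemize}

\noindent\textbf{The hybrids.} Encode triples $(t,l,\beta)$, with $0\le t\le T+1$, $1\le l\le m$ and $\beta\in\{0,1,*\}$, as inputs of $\mathsf K$. For $u\in\{0,1\}^m$, define the strings
\[
    \Enc_t(u)=\bigl(\mathsf K(t,l,u[l])\bigr)_{l=1}^m,\qquad
    \ell_t=\bigl(\mathsf K(t,l,*)\bigr)_{l=1}^m .
\]
Put $e_t=\Enc_t(u_t)$ for $t\le T$. Put $e_{T+1}=\ell_{T+1}$ if $u_T[1]=1$, and $e_{T+1}=\bot$ otherwise.

For $0\le h\le T+1$, the circuit $S_h$ acts on $(t,z)$, where $z=(z_1,\dots,z_m)$, as follows.
\begin{enumerate}
\item Suppose $t<h$. If $z\ne\ell_t$, output $\bot$. Otherwise output $\ell_{t+1}$ when $t+1<h$, and $e_h$ when $t+1=h$.
\item Suppose $h\le t\le T$. For each $l$, let $u[l]$ be the first $\beta\in\{0,1\}$ with $z_l=\mathsf K(t,l,\beta)$. If for some $l$ there is none, output $\bot$. Otherwise, when $t<T$, output $\Enc_{t+1}(\Phi(u))$. When $t=T$, output $\ell_{T+1}$ if $u[1]=1$, and $\bot$ if not.
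\item Suppose $t=T+1$. Output $z$ if $z=\ell_{T+1}$, and $\bot$ otherwise.
\end{enumerate}
For larger $t$ it outputs $\bot$. The circuit stores the key and at most one of the states $u_t$, so it has polynomial size. Let
\[
    X_0=(\iO(S_0),e_0),\qquad X_h=(\iO(S_h),\ell_0)\quad(h\ge1).
\]
Only $X_0$ is ever sampled by our algorithm. This takes polynomial time, because it involves no state other than $u_0$.

We claim that $X_h$ and $X_{h+1}$ can be distinguished with advantage at most $O(m2^{-N^2})$, for $0\le h\le T$. In both, resample $\mathsf K$ at the $3m$ points $(h,l,\beta)$.

In $X_h$, let $a_l$ be the new value at $(h,l,u_h[l])$, and let $a'_l$ be the new value at $(h,l,1-u_h[l])$. The only time-$h$ encoding that is output or published is $e_h=(a_1,\dots,a_m)=:a$. Hence each $a'_l$ is used only in the equality tests of rule~2. Delete these tests. At time $h$, the resulting circuit accepts only $z=a$, decodes it as $u_h$, and outputs $e_{h+1}$. The string $a$ is the output on $(h-1,\ell_{h-1})$ if $h\ge1$, and is the published string if $h=0$.

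In the resampled $X_{h+1}$, the uniform string $\ell_h$ plays exactly this role, and the behavior at all other times is the same. If we identify $\ell_h$ with $a$, the two circuits compute the same function and the published strings agree. The security of $\iO$ proves the claim.

Summing over $h$, the advantage in distinguishing $X_0$ from $X_{T+1}$ is $O(Tm2^{-N^2})=o(1)$.

\medskip\noindent\textbf{The algorithm.} Given a pair $(\widetilde S,z_0)$, run $\mathsf A$ on $(\widetilde S,z_0,T+1)$. Accept if it returns a string $z$ with $\widetilde S(T+1,z)\ne\bot$. We apply this test to $X_0$ and analyze it on $X_{T+1}$.

If $u_T[1]=1$, then $X_{T+1}$ is a valid line with labels $\ell_0,\dots,\ell_{T+1}$. The test accepts it with probability at least $2/3$.

If $u_T[1]=0$, then $S_{T+1}$ uses $\ell_{T+1}$ only in the test of rule~3. Resample the first block of $\ell_{T+1}$ and delete its test. The resulting circuit always outputs $\bot$ at time $T+1$, and is never accepted.

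So $X_0$ is accepted with probability at least $2/3-o(1)$ in the first case, and $o(1)$ in the second. Run two independent trials and accept if either accepts. This decides $\RUN$ in time $T^\alpha\poly(N)$, with polynomial memory beyond that of $\mathsf A$. \qed

\subsection{Proof of Theorem \ref{thm:convex}}
\label{app:convex}
We use a convex chain with a flat region, as in Woodworth and Srebro \citep{ws}. Its directions are codewords, so that any point correlated with a direction reveals it. The tool for this is the theorem of Guruswami and Sudan \citep{gs}: given $P$ distinct points of $\mathbb F_q^2$ and $k\ge1$, one can list in deterministic time $\poly(P,q,k)$ all polynomials of degree at most $k$ whose graphs contain more than $\sqrt{kP}$ of the points.

\medskip\noindent\textbf{The directions.} Take a line of length $T$, width $w$ and input size $N$. Let $n\ge1$ be an integer to be chosen, unrelated to the $n$ of Section~\ref{sec:main}. Put
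\[
    J=\lceil T/n\rceil,\qquad\theta=\frac1{8n},\qquad Q=\frac{24n}{\theta^2},
\]
and let $q$ be the smallest power of $4$ larger than $nwQ^3$. For $1\le i\le n$, \emph{message $i$} is the string $(\ell_J,\ell_{2J},\dots,\ell_{iJ})$. Its bits are the coefficients of a polynomial over $\mathbb F_q$ of degree less than $nw$. Let $\bv_i\in\R^{q^2}$ be $q^{-1/2}$ times the indicator of the graph of this polynomial. It is a unit vector.

Suppose that $\|\x_i\|^2\le6n$ and $|\langle\bv_i,\x_i\rangle|\ge\theta$. We claim that message $i$ can be recovered from $\x_i$ in time $\poly(n,N)$, apart from reading $\x_i$.

Call a coordinate of $\x_i$ heavy if its magnitude is at least $\theta/(2\sqrt q)$. There are at most $Qq$ heavy coordinates. The other coordinates contribute at most $\theta/2$ to the inner product. If $H$ heavy coordinates lie on the graph, the Cauchy--Schwarz inequality gives $\theta/2\le\sqrt{6nH/q}$. Hence
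\[
    H\ge q/Q>\sqrt{nw\cdot Qq}.
\]
The message therefore appears in the Guruswami--Sudan list, and $S$ identifies it. This proves the claim.

\medskip\noindent\textbf{The function.} For $\x=(\x_1,\dots,\x_n)\in\R^{nq^2}$, write $\tau_0=1$ and $\tau_i=\langle\bv_i,\x_i\rangle$. Let $\psi(u)$ equal $0$ for $u\le-1$, equal $(u+1)^2/4$ for $|u|\le1$, and equal $u$ for $u\ge1$. Put $\mu=1/(8n^2)$ and
\[
    h=\frac12\sum_{i=1}^n(\tau_{i-1}-\tau_i-2\theta)_+^2,\qquad
    W=3\|\x\|^2-4n,\qquad
    f=W+n\,\psi\Bigl(\frac{h-W}n\Bigr)+\frac\mu2\|\x\|^2 .
\]
The functions $h$ and $W$ are convex. The map $(a,a')\mapsto a'+n\psi((a-a')/n)$ is convex, nondecreasing in each argument, and at least $\max\{a,a'\}$. So $f$ is $\mu$-strongly convex and $f\ge\max\{h,W\}$. Since $0\le h\le1+2\|\x\|^2$,
\begin{equation}
\label{equ:zones}
    f=h+\tfrac\mu2\|\x\|^2\quad\text{if }\|\x\|^2\le n,
    \qquad
    f=W+\tfrac\mu2\|\x\|^2\quad\text{if }\|\x\|^2\ge6n .
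\end{equation}

The function $h$ is $4$-smooth and $\|\nabla h(\zero)\|\le1$. On the ball $\|\x\|^2\le6n$ we thus have $\|\nabla h-\nabla W\|\le1+10\|\x\|\le26\sqrt n$. Now $\nabla f=(1-\psi')\nabla W+\psi'\nabla h+\mu\x$, and $\psi'$ is $\frac12$-Lipschitz with values in $[0,1]$. So $\nabla f$ has Lipschitz constant at most $6+26^2/2+\mu$ on this ball. Together with \eqref{equ:zones}, this shows that $f$ is $400$-smooth on the whole space. We take $L=400$, so $\kappa=3200n^2$. We can take $\Delta=1$, since $0\le f^*\le f(\zero)\le\frac12$.

\medskip\noindent\textbf{Evaluation.} If $\|\x\|^2\ge6n$, use \eqref{equ:zones}. Otherwise run the decoder on every block. Let $i_0$ be the largest index whose message is recovered, or $0$ if there is none. This message determines $\bv_1,\dots,\bv_{i_0}$. If $i_0<n$, then $J$ calls to $S$ determine $\bv_{i_0+1}$.

For every $i>i_0$ we have $|\tau_i|<\theta$. So the terms of $h$ with $i\ge i_0+2$ vanish together with their gradients. The remaining computation is rational arithmetic of fixed degree. Thus $f$ has a description of size
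\[
    s=J\cdot\poly(N)+\poly(n,N),
\]
whose program can be written down in time $\poly(n,N)$.

\medskip\noindent\textbf{Solutions reveal the last label.} At $(\bv_1,\dots,\bv_n)$ we have $h=0$ and $\|\x\|^2=n$, so $f^*\le1/(16n)$. Take $\eps=1/(32n)$. Every $\eps$-optimal point satisfies $\max\{h,W\}<1/(8n)$, and in particular $\|\x\|^2\le6n$. If it had $\tau_n\le\theta$, then
\[
    \sum_{i=1}^n(\tau_{i-1}-\tau_i-2\theta)_+\ge1-\theta-2n\theta\ge\tfrac12 .
\]
The Cauchy--Schwarz inequality would give $h\ge1/(8n)$, a contradiction. So $\tau_n>\theta$, and decoding the last block yields $\ell_{nJ}=\ell_T$.

\medskip\noindent\textbf{The running time.} Suppose an algorithm achieves \eqref{equ:convextime}. We may assume $\delta\le\frac12$. For $n\le T$ we have $d=\poly(n,N)$ and $\Pi=\poly(N)$. The reduction then solves $\LINE$ in time
\[
    \bigl(n^{1-2\delta}J+n^{c'}\bigr)\poly(N),
\]
where $c'\ge1$ depends only on $c$. Choose $n=\lceil T^{1/(2c')}\rceil$. Since $J\le2T/n$, this time is at most
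\[
    \bigl(T^{1-\delta/c'}+T^{1/2}\bigr)\poly(N).
\]
Hence $\alpha(\LINE)<1$. Lemma~\ref{lem:crypto} gives $\alpha(\RUN)<1$, contrary to the hypothesis. \qed

\end{document}
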